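# The multivariable Chevalley restriction theorem fails exactly for $E_8$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We exhibit a Weyl group invariant of four vectors in the Cartan subalgebra of $E_8$ that does not extend to an adjoint invariant. This disproves the Chen–Ngô conjecture on commuting schemes, even in its reduced form. If there is no factor $E_8$, we prove that all Weyl group invariants of any number of vectors extend. We deduce the corresponding results for character varieties of $\mathbb Z^d$, and an extension of Schottky's relation to Jacobians of every genus $g\ge4$.

## 1. Introduction

Let $G$ be a connected complex reductive group with maximal torus $T$, Weyl group $W$, and Lie algebras $\mathfrak g\supset\mathfrak t$. Consider the restriction map
$$\mathrm{res}_d:\mathbb C[\mathfrak g^d]^G\longrightarrow\mathbb C[\mathfrak t^d]^W .$$
Let $\mathfrak C^d\subset\mathfrak g^d$ be the scheme of commuting $d$-tuples. In their work on the Hitchin map, Chen and Ngô [CN1] conjectured that $\mathfrak t^d/W\to\mathfrak C^d/\!/G$ is an isomorphism. This map is the normalization of $(\mathfrak C^d/\!/G)_{\rm red}$ [H]. So the reduced form of the conjecture says that this variety is normal, or equivalently that $\mathrm{res}_d$ is surjective.

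Similarly, $T^d/W$ is the normalization of its image $X^0_G(\mathbb Z^d)$ in the character variety of $\mathbb Z^d$. Sikora [Si, §2] proved that $X^0_G(\mathbb Z^d)$ is normal for $GL_n$, $SL_n$, $Sp_{2n}$ and $SO_n$. He asked whether this holds for spin groups and exceptional groups.

**Known results.** The case $d=1$ is Chevalley's theorem. For $d=2$, Joseph [J] proved surjectivity, and Li, Nadler and Yun [LNY] proved the full conjecture. For arbitrary $d$, Hunziker [H] proved surjectivity in the classical types and $G_2$. The full conjecture is proved for $GL_n$ by Vaccarino and Domokos (see [CN1]) and for symplectic groups in [CN2]. For orthogonal groups see [SXX] and §6.

Tevelev [T, p. 324] remarked without proof that Joseph's theorem extends to every $d$. This assertion is used in [M], and general surjectivity is also claimed in [P]. Theorem A shows that it is false. The two-variable proof uses the Parthasarathy–Ranga Rao–Varadarajan summands of a tensor product to separate $W$-orbits of pairs of extremal weights. With three factors there are too few summands: for $SL_2$, the module $(\mathbb C^2)^{\otimes3}$ has three summands but four orbits of weight triples.

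**Theorem A.**

1. *If $\mathfrak g$ has a factor $E_8$ and $d\ge4$, then $\mathrm{res}_d$ is not surjective. Hence $(\mathfrak C^d/\!/G)_{\rm red}$ is not normal, and the Chen–Ngô conjecture is false.*
2. *If $\mathfrak g$ has no factor $E_8$, then $\mathrm{res}_d$ is surjective for every $d$.*

**Theorem B.** *If $\mathfrak g$ has no factor $E_8$, then $X^0_G(\mathbb Z^d)\cong T^d/W$ for every $d$. Otherwise $X^0_G(\mathbb Z^d)$ is not normal for any $d\ge4$.*

The only case not decided here or by earlier work is that of a factor $E_8$ with $d=3$.

The missing invariant is explicit. Let $\Lambda=D_8^+\subset\mathbb R^4\oplus\mathbb R^4$ be the $E_8$ lattice. The isometry $J(a,b)=(-b,a)$ makes $\Lambda$ a free $\mathbb Z[i]$-module of rank 4. Let $z_1,\dots,z_4$ be the coordinates in a $\mathbb Z[i]$-basis, extended $\mathbb C$-linearly to $\mathfrak t=\Lambda\otimes_{\mathbb Z}\mathbb C$. Put
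$$\delta(x_1,\dots,x_4)=\det\big(z_k(x_l)\big),\qquad L(x)=\sum_{w\in W}\delta(wx_1,\dots,wx_4)^4 .$$
We prove that $L$ is not in the image of $\mathrm{res}_4$. This has a consequence for curves.

**Theorem C.** *For every $g\ge4$, the theta series*
$$\vartheta_g(\tau)=\sum_{\gamma\in\Lambda^g}\delta(\gamma_1,\dots,\gamma_4)^4\exp\Big(\pi i\sum_{j,k}\tau_{jk}(\gamma_j,\gamma_k)\Big)$$
*is not identically zero on the Siegel half-space, but vanishes at every period matrix of a curve of genus $g$.*

For $g=4$ this is a cusp form of weight 8, hence a multiple of Schottky's form [PY]. In that case Theorem C recovers Schottky's relation of 1888, which is an independent check on the argument. For $g>4$, the series is one component of a vector-valued modular form. The nonexistence theorem of [CS] concerns scalar-valued forms.

**Method.** Our problem has a cohomological analogue in Baird [B]. A $G$-space $X$ whose stabilizers all contain maximal tori is recovered from $X^T$ through the map $G\times_{N(T)}X^T\to X$, whose fibres are $G_x^0/N_{G_x^0}(T)$. For commuting tuples, the fibre over a general point of a root wall is $SL_2/N(T)$, which in the compact form is Baird's $\mathbb{RP}^2$.

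These fibres are invisible in rational cohomology. For polynomial covariants, averaging over a root subgroup gives an identity (Lemma 1). Combined with Casimir estimates in the spirit of Kostant [K], that identity produces the obstruction. The positive results come from traces, which play the role of transfers along partial quotients of Baird's map.

## 2. Preliminaries

Fix a nondegenerate invariant form $(\ ,\ )$ on $\mathfrak g$. Use it to identify tensors with multilinear forms, and regard $\mathfrak t^{\otimes n}$ as a subspace of $\mathfrak g^{\otimes n}$. In simply laced types, roots have norm 2.

Choose root vectors with $(e_\alpha,e_{-\alpha})=1$, so that $[e_\alpha,e_{-\alpha}]=\alpha$. Let $\mathfrak s_\alpha$ be the span of $e_\alpha,\alpha,e_{-\alpha}$, and let $\alpha^\perp\subset\mathfrak t$ be the wall. Let $\Pi$ be the equivariant projection onto $G$-invariant tensors. It commutes with all equivariant linear maps.

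**Lemma 1 (averaging over a root subgroup).** *Let $r\in(\alpha^\perp)^{\otimes n}$, $p\in\mathfrak s_\alpha$ and $q\in\mathfrak s_\alpha^{\otimes2}$. Write $\operatorname{tr}q$ for the contraction of $q$. Then*
$$\Pi(p\otimes r)=0,\qquad \Pi(q\otimes r)=\frac{\operatorname{tr}q}{(\alpha,\alpha)}\,\Pi(\alpha\otimes\alpha\otimes r).$$

*Proof.* The root subgroup $SU(2)$ fixes $r$, so we may replace $p$ and $q$ by their averages over it. The average of $p$ is zero. The average of $q$ lies in the one-dimensional space of invariants, so it is determined by its trace. ∎

For the rest of §2 and in §3, $\mathfrak g=\mathfrak e_8$.

**Lemma 2.** *If the Gram matrix of $b_1,\dots,b_4\in\Lambda$ is the Cartan matrix of $D_4$, then $\delta(b)^4\in\{0,1,16\}$, and the value 16 occurs. The polynomial $L$ is nonzero and real.*

*Proof.* Let $M$ be the lattice spanned by the $b_i$, and suppose $\delta(b)\ne0$. Then $|\delta(b)|^2=[\Lambda:M+JM]$. The square of this index is $\det(M+JM)\le4\cdot4$, with equality when $M\perp JM$. Equality holds for $M=D_4\oplus0$.

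The index is the norm of a Gaussian integer, so it is 1, 2 or 4. If it were 2, then $M+JM$ would be a root lattice of rank 8 and determinant 4, that is, $D_8$ or $E_7\oplus A_1$. Neither is generated by two $D_4$ root systems. In $D_8$ each such system is supported on four coordinates, and in $E_7\oplus A_1$ each lies in $E_7$. So $\delta(b)$ is a unit or twice a unit, and $L(b)>0$ for $M=D_4\oplus0$.

The element $w(a,b)=(a,-b)$ of $W$ anticommutes with $J$. So $\delta\circ w$ is a unit times $\bar\delta$, and $L$ is real. ∎

Let $\ell\in(\mathfrak t^{\otimes16})^W$ be the tensor, symmetric in each of four blocks of four slots, with $L(x)=\ell(x_1^{\otimes4},\dots,x_4^{\otimes4})$. It has two properties.

**(a)** *Every contraction of two slots of $\ell$ is zero.* Indeed the $z_k$ lie in one eigenspace of $J$, and this eigenspace is isotropic.

**(b)** *The tensor $\ell$ generates an irreducible $S_{16}$-module of shape $[4,4,4,4]$.* Indeed $L$ transforms by $\det^4$ under linear substitutions of $x_1,\dots,x_4$. By Schur–Weyl duality, $\ell$ lies in the isotypic component of this shape. The block-symmetric vectors in $[4,4,4,4]$ form a line, which gives irreducibility. In particular, symmetrizing any five slots kills $\ell$.

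For a set $I$ of four slots, let $\ell_{I,\alpha}$ be the 12-tensor obtained by inserting the root $\alpha$ in those slots. By (b), it lies in $(\alpha^\perp)^{\otimes12}$.

**Lemma 3.** *If the tensors $q_\alpha\in\mathfrak s_\alpha^{\otimes2}$ all have the same trace, then $\Pi\sum_\alpha q_\alpha\otimes\ell_{I,\alpha}=0$.*

*Proof.* By Lemma 1 it suffices to show that $\sum_\alpha\alpha\otimes\alpha\otimes\ell_{I,\alpha}=0$. This sum is the contraction of $\sum_\alpha\alpha^{\otimes6}$ with $\ell$ along four slots.

The degrees of $W(E_8)$ are $2,8,\dots$, so $\sum_\alpha\alpha(y)^6$ is a multiple of $(y,y)^3$. Hence $\sum_\alpha\alpha^{\otimes6}$ is a combination of products of three copies of the form. Only two of its six slots remain free, so each product contracts two slots of $\ell$ with each other. Now use (a). ∎

### Casimir estimates

Give tensors the Hermitian product $\langle\ ,\ \rangle$ induced by the compact form of $G$. The Casimir operator is self-adjoint, and acts on the irreducible module $V_\lambda$ by $c(\lambda)=(\lambda,\lambda+2\rho)$. In Bourbaki's numbering,
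$$c(\omega_1),\dots,c(\omega_8)=96,\ 144,\ 196,\ 300,\ 240,\ 180,\ 120,\ 60,$$
and $c(2\omega_8)=124$. Also $c(\lambda+\mu)\ge c(\lambda)+c(\mu)$. So the irreducible modules with $c<144$ are exactly the five summands in the standard decompositions
$$S^2\mathfrak g=\mathbb C\oplus V_{\omega_1}\oplus V_{2\omega_8},\qquad \textstyle\bigwedge^2\mathfrak g=\mathfrak g\oplus V_{\omega_7}.$$

Let $(b_a)$ be an orthonormal basis of $\mathfrak g$ for $(\ ,\ )$. Let $\Omega_{ij}$ be the operator $\sum_a\operatorname{ad}b_a\otimes\operatorname{ad}b_a$ acting on slots $i$ and $j$. Its eigenvalues on the five summands are, in order, $-60,-12,2,-30,0$. The Casimir operator of the first $k$ slots is
$$C_k=60k+2\sum_{i<j\le k}\Omega_{ij}.$$

Call a tensor *primitive* if it is killed both by contracting and by bracketing any two slots. If $t$ is primitive, then $\Omega_{ij}$ kills the part of $t$ that is skew in $i,j$. Writing $(ij)$ for the transposition, we also have
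$$\langle\Omega_{ij}t,t\rangle\ge-6\,\big\langle(1+(ij))t,\,t\big\rangle. \tag{1}$$
If $t$ is $G$-invariant, then for each $i$
$$\sum_{j\ne i}\Omega_{ij}t=-60\,t. \tag{2}$$

Let $H^k\subset S^k\mathfrak g$ be the traceless symmetric tensors. They are spanned by the $y^{\otimes k}$ with $(y,y)=0$. Define $m_k:S^k\mathfrak g\to\operatorname{End}\mathfrak g=\mathfrak g\otimes\mathfrak g$ by $m_k(y^{\otimes k})=(\operatorname{ad}y)^k$. For $y\in\mathfrak t$ and $k\ge1$,
$$m_k(y^{\otimes k})=\sum_\alpha\alpha(y)^k\,e_\alpha\otimes e_{-\alpha}. \tag{3}$$

**Lemma 4.** *For $k=3,4$, every Casimir eigenvalue on $H^k\cap\ker m_k$ is at least 144.*

*Proof.* An irreducible submodule with smaller eigenvalue embeds in $\operatorname{End}\mathfrak g$, and the embedding extends equivariantly to $S^k\mathfrak g$. So it suffices to show that every equivariant $A:S^k\mathfrak g\to\operatorname{End}\mathfrak g$ agrees on $H^k$ with a multiple of $m_k$.

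View $A$ as a polynomial map of degree $k$. For $y\in\mathfrak t$, the operator $A(y)$ commutes with $T$. So it preserves $\mathfrak t$, and $A(y)e_\alpha=a_\alpha(y)e_\alpha$. Under the stabilizer $W(E_7)$ of $\alpha$, the polynomial $a_\alpha$ is invariant and the map $y\mapsto A(y)\alpha$ is equivariant.

The basic invariants of $W(E_7)$ have degrees $2,6,\dots$, and their gradients generate its equivariant vector fields. Since $k\le4$, for null $y\in\mathfrak t$ we obtain
$$a_\alpha(y)=c\,\alpha(y)^k,\qquad A(y)\alpha=c'\alpha(y)^k\alpha+c''\alpha(y)^{k-1}y .$$
The constants do not depend on $\alpha$, by $W$-equivariance.

Apply the second formula to three roots $\alpha,\beta,\alpha+\beta$ and a generic null $y$. Since $k\ge3$, linearity of $A(y)$ forces $c'=c''=0$. Thus $A(y)=c(\operatorname{ad}y)^k$ for null $y\in\mathfrak t$. The conjugates of such $y$ are dense in the irreducible quadric $(y,y)=0$ of $\mathfrak g$, which completes the proof. ∎

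## 3. The obstruction for $E_8$

**Proposition 5.** $\Pi\ell=0$.

*Proof.* Suppose $u=\Pi\ell\ne0$. The tensor $\ell$ is primitive, by (a) and because $\mathfrak t$ is abelian. Hence $u$ is primitive.

**Step 1: mean values of the Casimir operators.** By (b), $M=\mathbb C[S_{16}]u$ is irreducible of shape $[4,4,4,4]$. Let $\bar\Omega_{ij}$ be $\Omega_{ij}|_M$ followed by orthogonal projection to $M$. It commutes with $S_2\times S_{14}$, under which
$$M=[2]\boxtimes[4,4,4,2]\ \oplus\ [1,1]\boxtimes[4,4,3,3].$$
By primitivity it vanishes on the second summand. So $\bar\Omega_{ij}=\frac c2(1+(ij))$, with $c$ independent of $i,j$.

Sum over the 120 pairs. The sum of all transpositions acts by the sum of the contents of the square diagram, which is 0. By (2) we get $60c=-480$, so $c=-8$. Since $u$ is symmetric in its first four slots,
$$\langle C_3u,u\rangle=132\,\|u\|^2,\qquad\langle C_4u,u\rangle=144\,\|u\|^2. \tag{4}$$

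**Step 2: $u$ is an eigenvector of $C_4$.** Let $m_k$ act on the first $k$ slots, and take $I=\{1,2,3,4\}$. By (3) and Lemma 3,
$$m_4u=\Pi\sum_\alpha e_\alpha\otimes e_{-\alpha}\otimes\ell_{I,\alpha}=0 .$$
By Lemma 4, only eigenvalues $\ge144$ of $C_4$ occur in $u$. By (4) their mean is 144. Therefore
$$C_4u=144\,u. \tag{5}$$

**Step 3: the invariant 15-tensor $v=m_3u$ is primitive.** By (3),
$$m_3\ell=\sum_\alpha e_\alpha\otimes e_{-\alpha}\otimes\ell(\alpha,\alpha,\alpha,\,\cdot\,).$$
Split each of the last 13 slots as $\mathbb C\alpha\oplus\alpha^\perp$. The tensor $\ell(\alpha,\alpha,\alpha,\cdot)$ is odd under the reflection $s_\alpha$. By (b), none of its terms has two or more factors $\alpha$. So every term has exactly one. Thus $m_3\ell$ is a sum of 13 tensors, each obtained by permuting the slots of
$$\tfrac12\sum_\alpha e_\alpha\otimes e_{-\alpha}\otimes\alpha\otimes\ell_{I,\alpha},\qquad I=\{1,2,3,k\}.$$

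Now contract or bracket two slots of this tensor.

- If either slot is among the last twelve, the result is zero. This uses (a), the commutativity of $\mathfrak t$, and the fact that $\alpha^\perp$ is orthogonal to $\mathfrak s_\alpha$ and commutes with it.
- Contracting two of the first three slots leaves one factor in $\mathfrak s_\alpha$. Then $\Pi$ kills the result by Lemma 1.
- Bracketing two of the first three slots leaves tensors $q_\alpha\in\mathfrak s_\alpha^{\otimes2}$ whose trace does not depend on $\alpha$. Then $\Pi$ kills the result by Lemma 3.

Hence $v=\Pi m_3\ell$ is primitive.

**Step 4: the symmetry of $v$.** Put $U(x)=u(x_1^{\otimes4},\dots,x_4^{\otimes4})$. Like $L$, it is invariant under $SL_4$ acting on the four variables. Let $\partial_i$ be the $\mathfrak g$-valued gradient in $x_i$. Put $D_i=\operatorname{ad}\partial_i$, a skew matrix of constant coefficient differential operators. Primitivity gives $[\partial_i,\partial_j]U=0$, so the $D_i$ may be reordered in any product applied to $U$.

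In expressions such as $(x_1,D_1^2x_1)U$, the derivatives act on $U$ only. With this convention, $2\sum_{i<j\le4}\Omega_{ij}$ acts on $U$ as
$$\sum_a([b_a,x_1],\partial_1)^2=-(x_1,D_1^2x_1).$$
So (5) reads
$$(x_1,D_1^2x_1)\,U=96\,U .$$
For $z\in\mathfrak g$, apply the operator $(z,[\partial_1,\partial_2])=(\partial_1,D_2z)$ to both sides. It kills $U$ and all its derivatives. By the Leibniz rule, only the terms in which $\partial_1$ hits an explicit $x_1$ survive. Since $D_1^2$ is a symmetric matrix, we get
$$(x_1,D_1^2D_2z)\,U=0. \tag{6}$$

Consider the linear map
$$\Psi:\mathbb C^4\otimes S^3(\mathbb C^4)^*\to\mathbb C[\mathfrak g^4\times\mathfrak g],\qquad x_l\otimes\partial_i\partial_j\partial_k\mapsto(x_l,D_iD_jD_kz)\,U .$$
It is well defined and $SL_4$-equivariant. Its source is the sum of two nonisomorphic irreducible modules: the kernel of contraction, and the multiples of $\sum_ix_i\otimes\partial_i$. The element $x_1\otimes\partial_1^2\partial_2$ lies in neither, so it generates the source. By (6), $\Psi=0$. In particular, $(x_l,D_1^3z)U=0$ for $l=1,\dots,4$.

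Up to a nonzero constant,
$$(y,D_1^3z)\,U=v(y,z,x_1,x_2^{\otimes4},x_3^{\otimes4},x_4^{\otimes4}).$$
This is skew in $y,z$. So it vanishes when $y$ equals any of the five variables $z,x_1,x_2,x_3,x_4$.

These variables divide the last 14 slots into five groups, and $v$ is symmetric within each group. For each group $B$, the vanishing says that $v+\sum_{j\in B}(1j)v=0$. Hence
$$\sum_{j=2}^{15}(1j)\,v=-5v. \tag{7}$$

**Step 5: the contradiction.** Since $v$ is invariant and primitive, (2), (1) and (7) give
$$-60\|v\|^2=\sum_{j=2}^{15}\langle\Omega_{1j}v,v\rangle\ \ge\ -6(14-5)\|v\|^2=-54\|v\|^2 .$$
So $m_3u=v=0$. Lemma 4 now gives $\langle C_3u,u\rangle\ge144\|u\|^2$, contradicting (4). ∎

**Proof of Theorem A(1).** The map $\mathrm{res}_d$ is the tensor product of the corresponding maps for the centre and the simple factors. So we may take $\mathfrak g=\mathfrak e_8$. By Proposition 5, every $G$-invariant 16-linear form pairs to zero with $\ell$. Equivalently, for $d\ge4$,
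$$\big(L(\partial_1,\dots,\partial_4)f\big)(0)=0\quad\text{for all } f\in\operatorname{im}(\mathrm{res}_d), \tag{8}$$
where the $\partial_i$ are now gradients on $\mathfrak t$. But $L$ is real and nonzero, so $(L(\partial)L)(0)>0$. Thus $L$ is not in the image. ∎

## 4. The remaining types

By [H], it suffices to prove Theorem A(2) for $F_4$, $E_6$ and $E_7$. Write $P=\mathbb C[\mathfrak t^d]$ and $R=\operatorname{im}(\mathrm{res}_d)$. We use Weyl's theorem that, for $S_n$ and $W(B_n)$, the invariants of any number of vectors are generated by polarizations of the invariants of one vector.

Let $V$ be the adjoint module for $E_6$ and $E_7$, and the 26-dimensional module for $F_4$. Its nonzero weights form one orbit $W\lambda$ and have multiplicity one.

Let $A:\mathfrak g^d\to\operatorname{End}V$ be an equivariant polynomial map. For $x\in\mathfrak t^d$, the operator $A(x)$ acts on the $\lambda$-weight line by a scalar $a(x)$. These polynomials $a$ form a subalgebra $R_\lambda\subset P^{W_\lambda}$. It is closed under polarization and contains each $\lambda(x_j)$. Restricting $\operatorname{tr}_V(x_jA(x))$ gives the transfer formula
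$$\sum_{w\in W/W_\lambda}w\big(\lambda(x_j)\,a\big)\in R\qquad(a\in R_\lambda). \tag{9}$$

If $R_\lambda=P^{W_\lambda}$, then $R=P^W$. To see this, let $f\in P^W$ be homogeneous of positive degree. In (9), take $a$ to be the derivative of $f$ in the variable $x_j$ along $\lambda$, and sum over $j$. The tensor $\sum_{\mu\in W\lambda}\mu\otimes\mu$ is a nonzero multiple of the form. By Euler's identity, the sum is a nonzero multiple of $f$.

We also use that $e_\beta e_{-\beta}$ acts on an extremal vector of weight $\mu$ by $\max\{(\beta,\mu),0\}$.

**Type $E_6$.** Here $\lambda=\alpha$ is a root and $W_\alpha=S_6$. For $x\in\mathfrak g$, define $A$ by $(A(x)p,q)=\operatorname{tr}(x^kpq)$ in the 27-dimensional module. Then
$$a(x)=\sum_{(\mu,\alpha)=1}\mu(x)^k .$$
The weights in this sum are $\alpha/2+\epsilon_i$, where $\epsilon_1,\dots,\epsilon_6$ are the standard weights of $A_5$. So $R_\alpha$ contains all power sums of the $\epsilon_i(x)$. By Weyl's theorem, $R_\alpha=P^{W_\alpha}$.

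**Type $F_4$.** Use the standard coordinates $t_1,\dots,t_4$, with $\lambda=t_1$ and $W_\lambda=W(B_3)$. For $k\ge1$, let $A(x)=\sum_a\big((\operatorname{ad}x)^kb_a\big)b_a$, acting on $V$. The corresponding scalar is
$$a_k(x)=\sum_{(\beta,\lambda)>0}(\beta,\lambda)\beta(x)^k .$$
Put $p_k=t_2^k+t_3^k+t_4^k$. For even $k$, modulo $t_1$,
$$a_k\equiv2p_k+2^{-k-1}\sum(\pm t_2\pm t_3\pm t_4)^k .$$
Modulo products of lower power sums, $a_2,a_4,a_6$ are therefore $3p_2,\ \frac32p_4,\ 3p_6$. So $t_1,a_2,a_4,a_6$ generate $\mathbb C[\mathfrak t]^{W_\lambda}$. By Weyl's theorem, $R_\lambda=P^{W_\lambda}$.

**Type $E_7$.** Here $\lambda=\alpha$ and $W_\alpha=W(D_6)$. Repeat the $E_6$ construction with the 56-dimensional module. The weights with $(\mu,\alpha)=1$ are $\alpha/2\pm\epsilon_i$, where $\epsilon_1,\dots,\epsilon_6$ is the standard orthonormal basis of $\alpha^\perp$. This gives $R_\alpha\supset P^{W(B_6)}$.

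By polarization it suffices to treat multilinear invariants. Let $n\ge1$, and let $f\in(\mathfrak t^{\otimes n})^W$ be orthogonal to all restrictions of $G$-invariant $n$-linear forms. We show that $f=0$.

Insert $\alpha$ in any one slot of $f$. The result is $W(D_6)$-invariant. By (9), it is orthogonal to all $W(B_6)$-invariant tensors. So it changes sign under every element of $W(B_6)\setminus W(D_6)$.

Take the orthogonal roots $\alpha_1=\alpha$, $\alpha_2=\epsilon_1+\epsilon_2$ and $\alpha_3=\epsilon_1-\epsilon_2$. The roots orthogonal to all three form a $D_4$. For $\{i,j,k\}=\{1,2,3\}$, let $\sigma_i$ be the reflection exchanging $\alpha_j$ and $\alpha_k$. In the $D_6$ orthogonal to $\alpha_i$, this $D_4$ occupies four coordinates. So $\sigma_i$ is a sign change of one of the other two coordinates.

Expand $f=\sum c(m)\,m$ in words $m$ in the orthogonal basis $\alpha_1,\alpha_2,\alpha_3,\epsilon_3,\dots,\epsilon_6$. We have shown that
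$$c(\sigma_im)=-c(m)\quad\text{whenever }\alpha_i\text{ occurs in }m. \tag{10}$$
We claim that $c(\sigma_1m)=-c(m)$ whenever any of the three roots occurs in $m$.

- If $\alpha_1$ occurs, this is (10).
- If only one root $\alpha_i$ occurs, then $\sigma_im=m$, so $c(m)=0$. Likewise $c(\sigma_1m)=0$.
- If exactly $\alpha_2$ and $\alpha_3$ occur, apply $\sigma_2$, then $\sigma_1$, then $\sigma_3$. Relation (10) applies at each of the three steps, and the resulting word is $\sigma_1m$.

So $f+\sigma_1f$ involves only $\epsilon_3,\dots,\epsilon_6$. It is also $W(B_6)$-invariant, so it is zero.

The map $\sigma_1$ is the reflection in $\epsilon_2$. Choose a root $\beta$ with $(\beta,\epsilon_2)=\frac12$. The plane rotation $r=\sigma_1s_\beta$ has trace $-\frac32$ on its plane, so it has infinite order. We have $rf=-f$, and hence $r^2f=f$. The powers of $r^2$ are dense in the rotation group of the plane, so $rf=f$. Thus $f=0$. This completes the proof of Theorem A. ∎

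**Proof of Theorem B.** The map $T^d/W\to G^d/\!/G$ is finite and injective [Si]. So it is an isomorphism onto its image exactly when it is surjective on all completed local rings.

Let $t\in T^d$. Its orbit is closed, and its stabilizer $H$ is reductive and contains $T$. Write $\mathfrak g=\mathfrak h\oplus\mathfrak m$ as $H$-modules. In the coordinates $(t_j\exp x_j)_j$, the tangent space to the orbit lies in $\mathfrak m^d$. Choose an $H$-stable complement $N$ to it in $\mathfrak m^d$. By Luna's slice theorem, the map on completed local rings is the completion of
$$\mathbb C[\mathfrak h^d\oplus N]^H\twoheadrightarrow\mathbb C[\mathfrak h^d]^H\to\mathbb C[\mathfrak t^d]^{W_t},\qquad W_t=N_H(T)/T .$$

If $\mathfrak g$ has no factor $E_8$, neither has $\mathfrak h$, since its roots form a subsystem of those of $\mathfrak g$. Apply Theorem A(2) to $H^0$, and take invariants under the finite group $H/H^0\cong W_t/W(H^0)$. This shows that the second arrow is surjective.

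If $\mathfrak g$ has a factor $E_8$ and $d\ge4$, surjectivity fails at $t=(1,\dots,1)$ by Theorem A(1). ∎

## 5. Schottky relations: proof of Theorem C

By Lemma 2, the Fourier coefficient of $\vartheta_g$ at the Gram matrix $D_4\oplus0$ is positive. So $\vartheta_g\not\equiv0$.

Let $G=E_8$, and let $C$ be a curve with period matrix $\tau$. For $x\in\mathfrak t^g$ put
$$\Theta(x)=\sum_{\gamma\in\Lambda^g}\exp\Big(\pi i\sum_{j,k}\tau_{jk}(\gamma_j,\gamma_k)+2\pi i\sum_j(\gamma_j,x_j)\Big).$$
Then $(L(\partial)\Theta)(0)=(2\pi i)^{16}|W|\,\vartheta_g(\tau)$. Let $\hat R$ be the ring of restrictions to $\mathfrak t^g$ of $G$-invariant formal power series on $\mathfrak g^g$. By (8), it suffices to prove that $\Theta\in\hat R$.

By continuity we may assume $\Theta(0)\ne0$. Indeed, Teichmüller space is connected, and $\Theta(0)\to1$ as $C$ degenerates to a rational curve with $g$ nodes.

Let $\mathcal M$ be the stack of $G$-bundles on $C$, and fix $p\in C$ with local coordinate $\zeta$. We use three published facts.

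1. $\operatorname{Pic}\mathcal M$ is generated by the level one bundle $\mathcal L$. For a line bundle $\kappa$ of degree $g-1$, the inverse determinant of cohomology of $\operatorname{ad}E\otimes\kappa$ is $\mathcal L^{60}$ [KNR, LS, So].
2. Pull-back to the affine Grassmannian identifies $H^0(\mathcal M,\mathcal L)$ with the $\mathfrak g(C\setminus p)$-invariant functionals on the basic module $\mathbb V$ of the affine algebra. By the Verlinde formula, this space is a line $\mathbb Cs$ [LS, So].
3. The subspace $\mathbb V^T$ is generated from the vacuum by the Heisenberg subalgebra $\hat{\mathfrak t}$ [FK].

A Poincaré bundle defines a morphism $j:\mathcal A\to\mathcal M$, where
$$\mathcal A=\operatorname{Jac}(C)\otimes\Lambda=\mathfrak t^g/(\Lambda^g+\tau\Lambda^g).$$
We claim that $j^*s\ne0$. Otherwise $s$ pulls back to zero on the smooth stack of $T$-bundles of degree zero. It then pulls back to zero on the formal neighbourhood of the identity in $T((\zeta))$. By fact 3, the functional $s$ kills $\mathbb V^T$. Being $T$-invariant, it is zero, a contradiction.

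Choose $\kappa$ with $h^0(\kappa)=0$, and let $\Delta$ be the canonical determinant section of $\mathcal L^{60}$. It is nonzero at the trivial bundle. The divisor of $j^*\Delta$ is that of
$$\prod_\alpha\theta(\alpha(x)+c),$$
where $\theta$ is Riemann's theta function and $c\in\mathbb C^g$ satisfies $\theta(c)\ne0$.

Since $\sum_\alpha\alpha\otimes\alpha$ is 60 times the form, $\operatorname{div}(j^*s)$ and $\operatorname{div}\Theta$ have the same Chern class. This class is a principal polarization, because $\Lambda$ is unimodular. So the two divisors differ by translation by a unique point $a\in\mathcal A$. Both divisors are $W$-invariant, so $W$ fixes $a$. Then $\alpha(a)=0$ for every root, and hence $a=0$.

It follows that
$$j^*\big(s^{60}/\Delta\big)=\text{const}\cdot\frac{\Theta(x)^{60}}{\prod_\alpha\theta(\alpha(x)+c)} \tag{11}$$
with a nonzero constant, because both sides are meromorphic functions on $\mathcal A$ with the same divisor.

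Choose $(0,1)$-forms $\eta_1,\dots,\eta_g$ on $C$ corresponding to the coordinates on $\operatorname{Jac}(C)$. The operators $\bar\partial+\sum_kx_k\eta_k$, for $x\in\mathfrak g^g$, define a $G$-equivariant holomorphic family of $G$-bundles. It extends the family over $\mathfrak t^g$. By GAGA, it is algebraic on each infinitesimal neighbourhood of 0. So $s^{60}/\Delta$ pulls back to an invariant power series on $\mathfrak g^g$, and (11) lies in $\hat R$.

The logarithm of the denominator in (11) is a series in the polynomials
$$\sum_\alpha\alpha(x_{k_1})\cdots\alpha(x_{k_n})=\operatorname{tr}(\operatorname{ad}x_{k_1}\cdots\operatorname{ad}x_{k_n}),$$
so it lies in $\hat R$ too. Taking logarithms in (11) gives $\log\Theta\in\hat R$. Hence $\Theta\in\hat R$. ∎

## 6. A remark on injectivity

The injectivity half of the Chen–Ngô conjecture can be tested against a known theorem. Nothing above depends on this remark.

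Let $\mathfrak g$ be simple, of rank $r$ and dual Coxeter number $h^\vee$. Divide $\bigwedge(\mathfrak g\oplus\mathfrak g)$ by the ideal generated by the three copies of $\mathfrak g$ in degree 2 that come from the bracket. Let $S$ be the class of the invariant form. The Cachazo–Douglas–Seiberg–Witten theorem, completed in [EK, CF], includes the statement $S^{h^\vee-1}\ne0$.

The form $\det\big((x_i,y_j)\big)_{i,j\le r+1}$ vanishes on $\mathfrak t$. Suppose it vanishes on the scheme $\mathfrak C^{2r+2}$. Then it is a sum of multilinear forms, each factoring through the bracket of two arguments. Antisymmetrizing in the $x_i$ and in the $y_j$ gives $S^{r+1}=0$. So $h^\vee\le r+1$, which holds only in types $A$ and $C$.

Thus $\mathfrak C^{2r+2}/\!/G$ is nonreduced in all other types. This is incompatible with the injectivity statement of [SXX] for $\mathfrak{so}_n$, $n\ge7$. The analogous failure with odd variables was observed for $\mathfrak{so}_7$ in [C].
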